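\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\BL}{\mathrm{dist}_{\mathrm{BL}}}

\begin{document}

\title{\bf Universality of eigenvalue spacings\\ in unitarily invariant convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
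\small
We give an approximate probabilistic representation for the spectrum of a random matrix drawn uniformly from an arbitrary unitarily invariant convex body, such as the unit ball of a Lorentz ideal. In every window of $\ell$ consecutive eigenvalues or singular values, the spacings divided by their means can be coupled with those of independent circular $\beta$-ensembles. The average error is $O(\ell^{-1/65})$, whatever the body, the dimension and the position of the window. As a consequence, the Wigner--Dyson spacing law holds, on average over any growing window, for every log-concave invariant ensemble. The potential need not be smooth, and it need not be a trace. We also determine the logarithmic volume of the unit ball of every unitarily invariant norm on $n\times n$ matrices up to an error $o(n)$.
\end{abstract}

\section{Introduction}

Much of what is known about a random point in a high-dimensional convex body comes from expressing that point through simpler random variables. For $\ell_p^n$ balls such an expression was found by Schechtman and Zinn \cite{SZ} and by Rachev and R\"uschendorf \cite{RR}. For Orlicz balls, Gibbs measures provide an asymptotic substitute \cite{KP}. In both cases the body is a sublevel set of a sum $\sum_i v(x_i)$.

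Lorentz balls are not of this form, since their norm depends on the non-increasing rearrangement $x^*$. Kabluchko, Prochno and Sonnleitner \cite{KPS} handled them by passing to the Weyl chamber. They showed that for a uniform point in the unit ball of $\ell_{q,1}^n$ the spacings satisfy
\begin{equation}\label{eq:KPS}
(x_j^*-x_{j+1}^*)_{j=1}^n\overset{\rm d}{=}\Big(\frac{1}{\kappa_q(j)}\cdot\frac{E_j}{E_1+\dots+E_{n+1}}\Big)_{j=1}^n,\qquad \kappa_q(j)=\sum_{i\le j}i^{1/q-1},
\end{equation}
with $x^*_{n+1}=0$ and independent standard exponential variables $E_j$. The geometry thus enters only through a deterministic scale for each spacing. Their conjecture on the empirical distribution in $\ell^n_{q,p}$ for $p>1$ has recently been proved by Matzberger and Prochno \cite{MP}.

Every $1$-symmetric norm has a non-commutative counterpart, obtained by applying it to the singular values of a matrix, and all unitarily invariant norms arise in this way. Here the precise theory has concentrated on the Schatten classes, where the body is again a sublevel set of a sum. Their logarithmic volume was found up to $o(n^2)$ in \cite{SR,KPT1}, intersections and moments were studied in \cite{KPT2,DFGZ}, and lower order terms appear in \cite{DMP,Son}.

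Sums play the same role in random matrix theory. For ensembles with weight $\exp(-n\sum_i v(\lambda_i))$ and regular $v$, the local statistics of the eigenvalues do not depend on $v$. This was proved for $\beta=2$ in \cite{PS,DKMVZ,LL} and for general $\beta$ in \cite{BEY,Shc,BFG}, and it holds even for a single spacing \cite{EY}. An averaged version under weaker regularity follows from \cite{LS,EHL}. Certain other weights have been treated as well, such as a fixed trace \cite{GG} or an additional smooth pair interaction \cite{GV}. To our knowledge, nothing has been proved about the spacings in a general unitarily invariant convex body, or even in the ball of a Lorentz ideal.

The aim of this paper is to show that the principle behind \eqref{eq:KPS} holds for all these bodies at once, with circular ensembles in place of exponential variables. Convexity is the only hypothesis.

Three ingredients of the proof come from earlier work. Convexity of the log-gas on the Weyl chamber and conditioning on the particles outside a window are used in \cite{BEY}. Displacement convexity in the spacings is the idea of \cite{EHL}. The comparison of free energies through independent blocks is in the spirit of \cite{LS}. What we add is a regularity estimate for the most likely configuration that uses only majorization (Lemma~\ref{lem:mode}), and a way of gluing blocks that respects the majorization order and therefore requires no knowledge of the potential.

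\section{Main results}

Fix $\beta>0$. A \emph{convex $\beta$-ensemble} of size $n$ is a random vector $\lambda_1<\dots<\lambda_n$ with density proportional to
\begin{equation}\label{eq:ensemble}
e^{-V(\lambda)}\prod_{i<j}(\lambda_j-\lambda_i)^\beta ,
\end{equation}
where $V\colon\R^n\to(-\infty,\infty]$ is any convex, permutation invariant function for which \eqref{eq:ensemble} has a finite positive integral. Its spacings are $g_j:=\lambda_{j+1}-\lambda_j$.

Let $\F\in\{\R,\mathbb C,\mathbb H\}$ and $\beta=\dim_\R\F$. Weyl's integration formula \cite{For} gives two families of examples.
\begin{enumerate}
\item[(a)] The eigenvalues of a self-adjoint matrix over $\F$ whose density $p$ is log-concave and invariant under unitary conjugation. Here $V(\lambda)=-\log p(\operatorname{diag}\lambda)$.
\item[(b)] The singular values of an $n\times n'$ matrix, $n\le n'$, whose density $p$ is log-concave and invariant under left and right unitary multiplication. Here $V=\infty$ outside $(0,\infty)^n$, and otherwise
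\[
V(s)=-\log p(\operatorname{diag}s)-\beta\sum_{i<j}\log(s_i+s_j)-\big(\beta(n'-n+1)-1\big)\sum_i\log s_i .
\]
\end{enumerate}
In particular, the uniform distribution on any unitarily invariant convex body is covered. This includes the unit balls of all Lorentz, Orlicz and Ky Fan norms, and their intersections.

We next describe the variables that replace the $E_j$. For an interval $I$ of integers and a sequence $x$, write $x_I:=\sum_{i\in I}x_i$. Let $K\ge2$ and $L:=K+1$, and let $X=(X_1,\dots,X_K)$ have density
\[
q(x)\propto\prod_{I\subseteq\{1,\dots,K\}}\sin^\beta(\pi x_I/L)\qquad\text{on}\quad\Omega:=\{x\in(0,\infty)^K\colon x_1+\dots+x_K<L\},
\]
where the product runs over non-empty intervals. Together with $X_0:=L-X_1-\dots-X_K$, these are the spacings of the circular $\beta$-ensemble with $L$ points on a circle of length $L$. The law of $(X_0,\dots,X_K)$ is invariant under cyclic shifts, so $\E X_j=1$. Let $Y=(Y_j)_{j\in\mathbb Z}$ be obtained by concatenating independent copies of $X$ and shifting the index by an independent offset, uniform on $\{0,\dots,K-1\}$.

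Throughout, constants depend only on $\beta$. Our first result is the representation.

\begin{thmalpha}\label{thm:rep}
Consider a convex $\beta$-ensemble of any size $n$. Let $J\subseteq\{1,\dots,n-1\}$ be an interval with $\ell$ elements, and let $K\ge 2$ satisfy $\ell^{1/16}\le K\le\ell^{1/8}$. Then the spacings can be coupled with $Y$ so that
\[
\frac1\ell\sum_{j\in J}\E\Big|\frac{g_j}{\E g_j}-Y_j\Big|\le CK^{-1/8}\log\ell .
\]
\end{thmalpha}

From this we deduce universality. Call $f\colon\R^m\to[-1,1]$ a \emph{test function} if it is $1$-Lipschitz for the $\ell_1$ norm, and let $\BL(\mu,\nu)$ be the supremum of $|\int f\dd\mu-\int f\dd\nu|$ over test functions. Put
\[
G_i:=\Big(\frac{g_i}{\E g_i},\dots,\frac{g_{i+m-1}}{\E g_{i+m-1}}\Big).
\]

\begin{thmalpha}\label{thm:univ}
For each $m\in\mathbb N$, the law of $(X_1,\dots,X_m)$ converges to a limit $\nu_{\beta,m}$ as $K\to\infty$. For every convex $\beta$-ensemble of any size $n$, every interval $J\subseteq\{1,\dots,n-m\}$ with $\ell$ elements and every test function $f$,
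\[
\frac1\ell\sum_{i\in J}\BL\big(\operatorname{Law}(G_i),\nu_{\beta,m}\big)\le Cm\,\ell^{-1/65}
\quad\text{and}\quad
\E\Big|\frac1\ell\sum_{i\in J}f(G_i)-\int f\dd\nu_{\beta,m}\Big|\le Cm\,\ell^{-1/65}.
\]
\end{thmalpha}

\begin{remark}
For $\beta\in\{1,2,4\}$, the limit $\nu_{\beta,m}$ is the classical Gaudin--Mehta law of $m$ consecutive spacings \cite{For}. For general $\beta$, the scaling limit of the circular ensemble is the $\mathrm{Sine}_\beta$ process \cite{KS,VV,Nak}.
\end{remark}

\begin{remark}
The window may grow arbitrarily slowly and may touch the edge of the spectrum. Some exceptional indices have to be allowed, since the extreme spacings differ between soft and hard edges. Convexity cannot simply be dropped, because every density on the Weyl chamber has the form \eqref{eq:ensemble} with some symmetric $V$. The exponents have not been optimized.
\end{remark}

The proof also yields volumes. Let $\|\cdot\|_E$ be a $1$-symmetric norm on $\R^n$ with $\|e_1\|_E=1$, and let $\mathbb B_E$ be the set of $n\times n$ matrices over $\F$ whose singular values $s$ satisfy $\|s\|_E\le1$. Then
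\[
\vol(\mathbb B_E)=a_{n,\beta}\int_{\substack{0\le s_1\le\dots\le s_n\\ \|s\|_E\le1}}\mathcal J(s)\dd s,\qquad
\mathcal J(s):=\prod_{i<j}(s_j^2-s_i^2)^\beta\prod_i s_i^{\beta-1},
\]
where $a_{n,\beta}$ is the constant in Weyl's formula and does not depend on the norm. Set
\[
c_\beta:=1-\frac\beta2+\frac\beta2\log\frac\beta2-\log\Gamma\Big(1+\frac\beta2\Big).
\]

\begin{thmalpha}\label{thm:vol}
Let $\sigma$ maximize $\mathcal J$ on the domain of integration. As $n\to\infty$, uniformly in the norm,
\[
\log\vol(\mathbb B_E)=\log a_{n,\beta}+\log\mathcal J(\sigma)+\sum_{i=1}^{n-1}\log(\sigma_{i+1}-\sigma_i)+c_\beta n+O(n^{15/16}\log^4n).
\]
\end{thmalpha}

Since $\log\mathcal J$ is concave on the chamber, one concave maximization determines the volume radius of $\mathbb B_E$ up to a factor $1+o(1/n)$.

For smooth one-body potentials, the results quoted in the introduction require no averaging over a window. We have not been able to remove the averaging in our generality, and we leave the following open.

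\begin{conjecture}\label{conj}
For fixed $m$, $\BL(\operatorname{Law}(G_i),\nu_{\beta,m})\to0$ as $\min\{i,n-i\}\to\infty$, uniformly over all convex $\beta$-ensembles.
\end{conjecture}

\section{Proofs of the main results}

We write $A\lesssim B$ for $A\le CB$, $\one$ for the vector of ones, and $\Ent$ for differential entropy. The letter $I$ always denotes a non-empty interval of indices. We use the convex function
\[
h(x):=x-1-\log x\ge0,\qquad\text{which satisfies}\qquad|x-1|+|\log x|\lesssim\sqrt{h(x)}+h(x).
\]
Two standard facts are needed repeatedly.

\emph{Borell's lemma} (see \cite{BGVV}). If $\xi$ is a real log-concave random variable, then $\|\xi\|_r\le Cr\,\E|\xi|$ for $r\ge1$. Moreover, $\mathbb P[|\xi|\le t]\ge0.9$ implies $\E|\xi|\le Ct$.

\emph{The Brascamp--Lieb inequality} \cite{BL}. Suppose that the density of a random vector $x$ in the positive orthant is $\prod_Ix_I^\beta$ times a log-concave function. The Hessian of its potential is then at least $\beta\sum_I\one_I\otimes\one_I/x_I^2$. Hence, for real numbers $\theta_I$ and any set $B$ of indices,
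\begin{equation}\label{eq:BL}
\Var\Big[\sum_I\theta_Ix_I\Big]\le\frac1\beta\sum_I\theta_I^2\,\E x_I^2,\qquad \Var\Big[\sum_{j\in B}\log x_j\Big]\le\frac{|B|}\beta .
\end{equation}

\subsection{The most likely spacings}\label{sec:mode}

Let $N:=n-1$. For $g\in\R^N$, let $\lambda(g)\in\R^n$ be the vector with spacings $g$ and sum zero. Let $W$ be a convex, lower semicontinuous, permutation invariant function on the hyperplane $\{\sum_i\lambda_i=0\}$, with values in $(-\infty,\infty]$. Put
\begin{equation}\label{eq:U}
U(g):=W(\lambda(g))-\beta\sum_I\log g_I\quad\text{for }g\in(0,\infty)^N,\qquad Z:=\int e^{-U(g)}\dd g,
\end{equation}
and assume that $0<Z<\infty$.

The spacings of any convex $\beta$-ensemble have a density $e^{-U}/Z$ of this form. Indeed, the function $\lambda\mapsto-\log\int_\R e^{-V(\lambda+t\one)}\dd t$ is convex by Pr\'ekopa's theorem, and we take $W$ to be its lower semicontinuous hull.

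For $1\le k\le N$, define
\[
T_k(g):=\sum_{i>k}\lambda_i(g)=\sum_{j=1}^N\mathsf G(k,j)g_j,\qquad
\mathsf G(k,j):=\frac{\min\{k,j\}(n-\max\{k,j\})}n=\frac{j(n-k)}n-(j-k)_+ .
\]
Suppose $g,g'\in(0,\infty)^N$ and $T_k(g')\le T_k(g)$ for all $k$. Then $\lambda(g')$ is majorized by $\lambda(g)$, so it is a convex combination of permutations of $\lambda(g)$. Therefore
\begin{equation}\label{eq:schur}
W(\lambda(g'))\le W(\lambda(g)).
\end{equation}

The function $U$ is strictly convex and lower semicontinuous. It tends to infinity at the boundary of the orthant and, since $Z<\infty$, at infinity. Let $d\in(0,\infty)^N$ be its unique minimizer, and put $D:=d_1+\dots+d_N$. Since $\mathsf G\ge1/n$, we have $T_k(d)\ge D/n$.

\begin{lemma}\label{lem:mode}
\begin{enumerate}
\item[(i)] For all $g\in(0,\infty)^N$, we have $U(g)\ge U(d)+\beta\sum_Ih(g_I/d_I)$.
\item[(ii)] If $y\in\R^N$ and $T_k(y)\le0$ for all $k$, then $\sum_Iy_I/d_I\le0$.
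\item[(iii)] We have
\[
\sum_{1\le k<l\le N}\frac{(d_k-d_l)^2}{d_{[k,l-1]}\,d_{[k+1,l]}}\le2+10\log n .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta\downarrow0$ in the inequality $U(d+\theta(g-d))\ge U(d)$ and use the convexity of $W$. This gives
\[
W(\lambda(g))-W(\lambda(d))\ge\beta\sum_I\Big(\frac{g_I}{d_I}-1\Big),
\]
which is (i). Taking $g=d+\theta y$ with small $\theta>0$ and using \eqref{eq:schur}, we obtain (ii).

For (iii), we first apply (ii) to $y=Dn^{-3}\one-d$. This is allowed because $T_k(\one)=k(n-k)/2$. We get $Dn^{-3}\sum_I|I|/d_I\le n^2$, and hence $d_j\ge Dn^{-5}$ for every $j$.

Next, let $\gamma:=\lambda(d)$ and $F_i:=\sum_{j\ne i}1/(\gamma_i-\gamma_j)$. If $y$ is the vector of spacings of $e_k-e_{k+1}\in\R^n$, then $T_k(y)=-1$ and all other $T_j(y)$ vanish. For this $y$, (ii) says that $F_k\le F_{k+1}$. Pairing the term $j=l+1$ of $F_{k+1}$ with the term $j=l$ of $F_k$, we find
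\begin{equation}\label{eq:force}
0\le F_{k+1}-F_k=\frac1{d_{[1,k]}}+\frac1{d_{[k,N]}}+\sum_{l\ne k}c_{kl}(d_l-d_k),
\end{equation}
where $c_{kl}=c_{lk}=1/(d_{[k,l-1]}d_{[k+1,l]})$ for $k<l$. Multiplying by $d_k$ and summing over $k$ yields
\[
\sum_{k<l}c_{kl}(d_k-d_l)^2\le\sum_k\Big(\frac{d_k}{d_{[1,k]}}+\frac{d_k}{d_{[k,N]}}\Big)\le2+\log\frac D{d_1}+\log\frac D{d_N}\le2+10\log n.\qedhere
\]
\end{proof}

\subsection{The circular ensemble}

In this subsection $I\subseteq\{1,\dots,K\}$. The function $s\mapsto\sin(\pi s/L)/s$ is log-concave on $(0,L)$, so \eqref{eq:BL} applies to $X$.

\begin{lemma}\label{lem:circ}
With $p:=1+\beta/2$, we have $\|1/X_1\|_p\lesssim1$. Moreover, $\E|X_I-|I||\lesssim\log K$ for every $I$.
\end{lemma}

\begin{proof}
By Pr\'ekopa's theorem, $X_1$ has a density $s^\beta\psi(s)$ with $\psi$ log-concave. For such $\psi$, the function $t\mapsto\Gamma(t)^{-1}\int_0^\infty s^{t-1}\psi(s)\dd s$ is log-concave on $(0,\infty)$ \cite{Bor}. Since $\E X_1=1$, its values at $\beta+1$ and $\beta+2$ are $1/\Gamma(\beta+1)$ and $1/\Gamma(\beta+2)$. This bounds its value at $\beta+1-p>0$, and the first claim follows.

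For the second claim, cyclic invariance and the triangle inequality reduce the matter to $I=\{1,\dots,r\}$ with $r\le K/2$. Put $\xi_0:=0$ and $\xi_i:=X_1+\dots+X_i$, and let $S_a(i)$ be the mean of $\xi_i,\dots,\xi_{i+a-1}$. If $a\le j-i\le2a$, then $S_a(j)-S_a(i)$ is an average of $a^2$ distinct variables $X_{I'}$ with $|I'|\le3a$. By Borell's lemma $\E X_{I'}^2\lesssim a^2$, so \eqref{eq:BL} gives
\[
\Var[S_a(j)-S_a(i)]\lesssim1 .
\]
Now $S_1(i)=\xi_i$ and $S_{2a}(i)-S_a(i)=\frac12(S_a(i+a)-S_a(i))$. Starting from $i=0$ and from $i=r$, we double $a$ until $r/2<a\le r$. This writes $\xi_r-\xi_0$ as a sum of $O(\log K)$ terms of bounded variance.
\end{proof}

Define the block energy and its normalization by
\[
\cH(x):=\beta\sum_Ih\Big(\frac{x_I}{|I|}\Big),\qquad z:=\frac1{q(\one)}=\frac{L^K}{K!}\cdot\frac{\Gamma(1+\beta L/2)}{\Gamma(1+\beta/2)^L\,L^{\beta L/2}} .
\]
The formula for $z$ follows from Dyson's integral \cite{For} and the fact that the Vandermonde determinant of the $L$-th roots of unity has modulus $L^{L/2}$. By Stirling's formula,
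\begin{equation}\label{eq:z}
\log z=c_\beta K+O(\log K).
\end{equation}

\begin{lemma}\label{lem:tangent}
\begin{enumerate}
\item[(i)] On $\Omega$ we have $e^{-\cH}\ge zq$.
\item[(ii)] Let $u=(u^1,\dots,u^M)$ be a log-concave random vector in $((0,\infty)^K)^M$ with a density. Then $u$ can be coupled with independent copies $X^1,\dots,X^M$ of $X$ so that
\[
\sum_b\E\cH(u^b)-\Ent(u)+M\log z\ge\beta\sum_{b,j}\E h\Big(\frac{u^b_j}{X^b_j}\Big)-C\log K\sum_{b,I}\frac{\E|u_I^b-|I||}{(L-|I|)^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi:=\cH+\log q$. Up to an affine function, $\Phi(x)$ equals $\beta\sum_I\log(\sin(\pi x_I/L)/x_I)$, so $\Phi$ is concave. The point $\one$ minimizes $\cH$, and by cyclic invariance it maximizes $q$. Hence $\nabla\Phi(\one)=0$ and $\Phi\le\Phi(\one)=-\log z$. This proves (i).

Since $\nabla\Phi(\one)=0$, we also have
\[
\nabla\Phi(x)=\beta\sum_I\big(\omega(x_I)-\omega(|I|)\big)\one_I,\qquad\text{where }\omega(s):=\frac\pi L\cot\frac{\pi s}L-\frac1s .
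\]
On $(0,L)$ we have $|\omega'(s)|=\sum_{k\ne0}(s-kL)^{-2}\lesssim(L-s)^{-2}$. With $r:=L-|I|$, it follows that
\[
|\omega(X_I)-\omega(|I|)|\lesssim\frac{|X_I-|I||}{r^2}\cdot\frac r{L-X_I}.
\]
Here $L-X_I$ is a sum of $r$ of the variables $X_0,\dots,X_K$. By Jensen's inequality, the last factor has $L_p$ norm at most $\|1/X_1\|_p$. Lemma~\ref{lem:circ}, Borell's lemma and H\"older's inequality now give
\begin{equation}\label{eq:omega}
\|\omega(X_I)-\omega(|I|)\|_{1+\beta/4}\lesssim\frac{\log K}{(L-|I|)^2}.
\end{equation}

Let $Q:=q^{\otimes M}$ be the density of $\mathbf X=(X^1,\dots,X^M)$. We couple by the Brenier map, $u=\nabla\varphi(\mathbf X)$ with $\varphi$ convex. We claim that
\begin{equation}\label{eq:above}
\Ent(u)\le\Ent(\mathbf X)-\E\langle\nabla\log Q(\mathbf X),u-\mathbf X\rangle .
\end{equation}
This is a standard inequality (compare \cite{CE}), but we verify it because $\nabla\log Q$ need not be square integrable. By McCann's change of variables formula \cite{McC},
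\[
\Ent(u)-\Ent(\mathbf X)=\E\log\det\nabla^2\varphi(\mathbf X)\le\E\operatorname{tr}\nabla^2\varphi(\mathbf X)-KM,
\]
where the Hessian is taken in the sense of Alexandrov. Its trace is dominated by the distributional Laplacian. For $\tau>0$, the function $(Q-\tau)_+$ is Lipschitz with compact support in $\Omega^M$, so
\[
\int(Q-\tau)_+\operatorname{tr}\nabla^2\varphi\le-\int_{\{Q>\tau\}}\langle\nabla Q,\nabla\varphi\rangle .
\]
We may let $\tau\downarrow0$, since $\nabla\log Q(\mathbf X)\in L_p$ and $u$ has all moments. In the same way $KM=-\E\langle\nabla\log Q(\mathbf X),\mathbf X\rangle$, and \eqref{eq:above} follows.

For each block we have the identity
\[
\cH(u^b)=\cH(X^b)+\langle\nabla\cH(X^b),u^b-X^b\rangle+\beta\sum_Ih(u_I^b/X_I^b).
\]
Combining it with \eqref{eq:above} and keeping only the intervals of length one, we get
\[
\sum_b\E\cH(u^b)-\Ent(u)\ge\sum_b\E\big[\Phi(X^b)+\langle\nabla\Phi(X^b),u^b-X^b\rangle\big]+\beta\sum_{b,j}\E h(u_j^b/X_j^b).
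\]
By concavity of $\Phi$, the bracket is at least $-\log z+\langle\nabla\Phi(X^b),u^b-\one\rangle$. We bound the expectation of this inner product by H\"older's inequality, using \eqref{eq:omega} and Borell's lemma for $u_I^b-|I|$. This proves (ii).
\end{proof}

\subsection{Comparison of free energies}

We return to the setting of Section~\ref{sec:mode}. For $o\in\{0,\dots,K-1\}$, the \emph{blocks with offset $o$} are those intervals $o+bK+\{1,\dots,K\}$, $b\in\mathbb Z$, that lie in $\{1,\dots,N\}$. For a block $B$, put $\bar d_B:=d_B/K$.

\begin{proposition}\label{prop:main}
Let $N\ge N_0(\beta)$ and $N^{1/16}\le K\le N^{1/8}$, and put $\Delta:=NK^{-1/2}\log^4N$. Let $g$ have the density $e^{-U}/Z$.
\begin{enumerate}
\item[(i)] We have $\big|\log Z+U(d)-\sum_j\log d_j-c_\beta N\big|\lesssim\Delta$.
\item[(ii)] For each offset $o$ there are a family $\cG$ of blocks, covering all but $CN/K$ indices, and a coupling of $g$ with independent copies $X^B$ of $X$, $B\in\cG$, such that
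\[
H_o:=\sum_{B\in\cG}\sum_{j\in B}\E h\Big(\frac{g_j}{\bar d_BX_j^B}\Big)\qquad\text{satisfies}\qquad\frac1K\sum_oH_o\lesssim\Delta .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a priori bounds.} Put $r_I:=g_I/d_I$. By convexity of $U$, for $0<\theta\le1$,
\[
\int e^{-(U-U(d))}\ge\theta^N\int e^{-\theta(U-U(d))}.
\]
Differentiating at $\theta=1$ gives $\E U(g)-U(d)\le N$. By Lemma~\ref{lem:mode}(i),
\begin{equation}\label{eq:apriori}
\sum_I\E h(r_I)\le N/\beta .
\end{equation}

If $I$ is split into two intervals $I'$ and $I''$, then $r_I$ is a convex combination of $r_{I'}$ and $r_{I''}$, so $h(r_I)\le h(r_{I'})+h(r_{I''})$. Sum this over all $I$ of length $a$ and over all $a-1$ splittings. Each interval occurs at most twice on the right, and therefore $\sum_{|I|=a}\E h(r_I)\lesssim N/a$. By the Cauchy--Schwarz inequality, $\sum_{|I|=a}\E|r_I-1|\lesssim N/\sqrt a$.

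An interval of length $a\le K$ lies in a block for at most $L-a$ offsets. Summing over the blocks $B$ with offset $o$, we conclude that
\begin{equation}\label{eq:offset}
R_o:=\sum_B\sum_{I\subseteq B}\frac{|I|\,\E|r_I-1|}{(L-|I|)^2}\qquad\text{satisfies}\qquad\frac1K\sum_oR_o\lesssim\frac NK\sum_{a=1}^K\frac{\sqrt a}{L-a}\lesssim\frac{N\log K}{\sqrt K}.
\end{equation}

\emph{Step 2: good blocks.} Fix an offset. Let $\varepsilon:=K^{-2}$, and let $D'$ be the sum of the $d_j$ with $n/K\le j\le n-n/K$. Call a block $B$ \emph{good} if
\[
B\subseteq[n/K,\,n-n/K],\qquad d_B\le K^2D'/n,\qquad\max_{j\in B}d_j\le e^\varepsilon\min_{j\in B}d_j .
\]
Let $\cG$ be the family of good blocks, and call an index \emph{bad} if it lies in none of them.

Of the blocks satisfying the first condition, at most $n/K^2$ violate the second. The terms with $l=k+1$ in Lemma~\ref{lem:mode}(iii) give $\sum_k\log^2(d_{k+1}/d_k)\lesssim\log n$. A block violating the third condition contributes at least $\varepsilon^2/K$ to this sum, so there are $O(K^5\log n)$ such blocks. As $K\le N^{1/8}$, the number of bad indices is $O(N/K)$.

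We have $\mathsf G(k,j)\ge n/K^2$ for $k,j\in[n/K,n-n/K]$. Hence
\begin{equation}\label{eq:slack}
d_B\le K^4n^{-2}\,T_k(d)\qquad\text{for }k\in B\in\cG .
\end{equation}

Put $\Lambda:=\log Z+U(d)-\sum_j\log d_j-|\cG|\log z$. We bound $\Lambda$ from both sides.

\emph{Step 3: the lower bound $\Lambda\ge-C\Delta$.} By Lemma~\ref{lem:circ}, Borell's lemma and a union bound, there is $\rho\le C\log^2K$, $\rho\ge 1$, such that
\[
A:=\{x\in\Omega\colon|x_I-|I||\le\rho\text{ for all }I\}\qquad\text{satisfies}\qquad\mathbb P[X\in A]\ge1/2 .
\]
Let $t:=K^{-1/2}$ and $\eta:=n^{-5}$, and let $P$ be the orthogonal projection of $\R^K$ onto the two-dimensional space of affine sequences. For $x\in A$, set
\[
v:=x-\one,\qquad v':=(1-t)\big(v-(1-\eta)Pv\big).
\]
Summation by parts gives $\|Pv\|_\infty\lesssim\rho/K$. Consequently
\begin{equation}\label{eq:v}
|v'_I|\lesssim\rho\quad\text{for all }I,\qquad\langle v',\psi\rangle=(1-t)\eta\langle v,\psi\rangle\quad\text{for all affine }\psi .
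\end{equation}

We now define $y\in\R^N$. For each good block $B$, choose $x^B\in A$ and let $y$ equal $\bar d_Bv'$ on $B$, with $v'$ formed from $x^B$. For each bad $j$, choose $y_j\in[-\eta d_j,\eta d_j]$. Write $\xi_I:=1+y_I/d_I$. The following three estimates hold for all these choices.

(a) \emph{Intervals inside a good block.} For $I\subseteq B\in\cG$, the number $\alpha:=(1-t)\bar d_B|I|/d_I$ lies in $[1-2t,1-t/2]$, and
\[
\xi_I=\alpha\,\frac{x^B_I}{|I|}+(1-\alpha)(1-\zeta),\qquad\zeta:=\frac{\alpha(1-\eta)(Pv)_I}{(1-\alpha)|I|},\qquad|\zeta|\lesssim\frac\rho{Kt}.
\]
For large $N$ we have $|\zeta|\le1/2$, so $\xi_I\ge t/4$. By convexity, $h(\xi_I)\le h(x_I^B/|I|)+C\rho^2/(K^2t)$. Therefore
\[
\beta\sum_{I\subseteq B}h(\xi_I)\le\cH(x^B)+C\rho^2\sqrt K .
\]

(b) \emph{All other intervals.} Let $I=[k,l]$ lie in no good block. By (a), $d_j+y_j\ge td_j/4$ for every $j$. Thus $\xi_I\ge t/4$ and $h(\xi_I)\lesssim(\xi_I-1)^2\log K$.

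By \eqref{eq:v}, the bad indices in $I$ and the good blocks contained in $I$ contribute $O(\eta d_I)$ to $y_I$. A good block containing $k$ contributes $O(\rho d_k)$, and likewise for $l$. Hence
\[
|\xi_I-1|\lesssim\eta+\rho\,\frac{d_k\one_{\{k\text{ not bad}\}}+d_l\one_{\{l\text{ not bad}\}}}{d_I}.
\]
For $k\in B\in\cG$ we have $l>\max B$. We use
\[
d_k^2\le(d_k-d_l)^2+2d_kd_l\qquad\text{and}\qquad\sum_{l>\max B}\frac{d_l}{d_{[k,l]}^2}\le\frac1{d_{[k,\max B]}} .
\]
Together with Lemma~\ref{lem:mode}(iii), these give
\[
\sum_{B\in\cG}\sum_{k\in B}\sum_{l>\max B}\frac{d_k^2}{d_{[k,l]}^2}\lesssim\log n+\sum_{B\in\cG}\sum_{k\in B}\frac{d_k}{d_{[k,\max B]}}\lesssim\frac{N\log N}K .
\]
The right endpoints are handled symmetrically. So the intervals in (b) satisfy
\[
\sum_Ih(\xi_I)\lesssim NK^{-1}\log^6N\lesssim\Delta .
\]

(c) \emph{Majorization.} Fix $k$. On a good block not containing $k$, the function $\mathsf G(k,\cdot)$ is affine. On a good block containing $k$, it is an affine function minus $(j-k)_+$. These affine functions are bounded by $n$. By \eqref{eq:v}, they and the bad indices contribute at most $C\eta\rho nD\le C\rho n^{-3}T_k(d)$ to $|T_k(y)|$. If $k\in B\in\cG$, the remaining term is
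\[
\bar d_B\Big|\sum_{j\in B}(j-k)_+v'_j\Big|\lesssim\bar d_BK\rho=\rho\,d_B .
\]
By \eqref{eq:slack}, it follows that $|T_k(y)|\le sT_k(d)$ for all $k$, where $s:=C\rho K^4n^{-2}$.

Now let $g':=(1-s)(d+y)$. By (c), $T_k(g')\le T_k(d)$ for all $k$, so \eqref{eq:schur} gives $W(\lambda(g'))\le W(\lambda(d))$. Lemma~\ref{lem:mode}(ii), applied to $-y-sd$, gives $-\sum_Iy_I/d_I\le sn^2$. Using (a), (b) and $sn^2\lesssim\Delta$, we obtain
\[
U(g')-U(d)\le-\beta\sum_I\log\big((1-s)\xi_I\big)\le\beta\sum_Ih(\xi_I)+Csn^2\le\sum_{B\in\cG}\cH(x^B)+C\Delta .
\]

The map from $(x^B)_{B\in\cG}$ and $(y_j)_{j\text{ bad}}$ to $g'$ is affine and injective, with Jacobian
\[
(1-s)^N\prod_{B\in\cG}\bar d_B^{\,K}(1-t)^K\eta^2 .
\]
Moreover, $\bar d_B^{\,K}\ge\prod_{j\in B}d_j$, and $\int_Ae^{-\cH}\ge z/2$ by Lemma~\ref{lem:tangent}(i). Integrating $e^{-U}$ over the image of this map gives
\[
Z\ge e^{-U(d)-C\Delta}(1-s)^N\Big(\frac z2(1-t)^K\eta^2\Big)^{|\cG|}(2\eta)^{\#\{\text{bad indices}\}}\prod_{j=1}^Nd_j .
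\]
There are $O(N/K)$ good blocks and $O(N/K)$ bad indices, so $\Lambda\ge-C\Delta$.

\emph{Step 4: the upper bound.} For $B\in\cG$, let $u^B:=(g_j/\bar d_B)_{j\in B}$. The vector $u=(u^B)_{B\in\cG}$ is log-concave. We start from $-\log Z=\E U(g)-\Ent(g)$. Lemma~\ref{lem:mode}(i) and the non-negativity of $h$ give
\[
\E U(g)\ge U(d)+\beta\sum_{B\in\cG}\sum_{I\subseteq B}\E h(r_I)+\beta\sum_{j\text{ bad}}\E h(g_j/d_j).
\]
Subadditivity of entropy gives
\[
\Ent(g)\le\Ent(u)+\sum_{j\text{ bad}}\Ent(g_j/d_j)+\sum_{j=1}^N\log d_j+N\varepsilon .
\]
For a bad index, $\beta\E h(g_j/d_j)-\Ent(g_j/d_j)\ge-\log\int_0^\infty e^{-\beta h}\ge-C$.

For $I\subseteq B\in\cG$, the numbers $u_I^B/|I|$ and $r_I$ differ by a factor in $[e^{-\varepsilon},e^\varepsilon]$. Hence
\[
h(u_I^B/|I|)\le h(r_I)+C\varepsilon(1+h(r_I)),\qquad|u_I^B-|I||\lesssim|I|\,(|r_I-1|+\varepsilon).
\]
The first inequality and \eqref{eq:apriori} show that
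\[
-\log Z\ge U(d)-\sum_j\log d_j+\sum_{B\in\cG}\E\cH(u^B)-\Ent(u)-CN/K .
\]
The second inequality and Lemma~\ref{lem:tangent}(ii) then provide a coupling for which
\[
\Lambda\le-\beta H_o+C(N/K+R_o\log K).
\]

Combined with Step 3, this gives $H_o\lesssim\Delta+R_o\log K$, and (ii) follows from \eqref{eq:offset}. For an offset that minimizes $R_o$ we get $|\Lambda|\lesssim\Delta$, and (i) follows from \eqref{eq:z}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rep}}

The left-hand side in the theorem is at most $2$, so we may assume that $\ell\ge N_0(\beta)$.

The spacings in $J$ involve $\ell+1$ consecutive particles. Let $\cO$ be the vector of all other particles, and let $(a_-,a_+)$ be the interval between the two nearest of them, with infinite endpoints allowed. Given $\cO$, the $\ell+1$ particles have a density of the form \eqref{eq:ensemble}. Its potential is
\[
\mu\mapsto V(\mu,\cO)-\beta\sum_{i,k}\log|\mu_i-\cO_k|\qquad\text{on }(a_-,a_+)^{\ell+1},
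\]
and $\infty$ elsewhere. This function is convex and permutation invariant. So the conditional law is again a convex $\beta$-ensemble, and Proposition~\ref{prop:main} applies to it with $N=\ell$.

Fix an offset $o$. The family $\cG$ and the scales $\bar d_B$ now depend on $\cO$. The couplings in Proposition~\ref{prop:main}(ii) are optimal transport plans, so they can be chosen measurably in $\cO$ \cite[Corollary 5.22]{Vil}. We fill the remaining blocks with further independent copies of $X$. This couples $g$ with a sequence $Y$ of independent copies of $X$ at offset $o$.

We next replace the random scales by deterministic ones. For each block $B\subseteq J$, put
\[
\phi_B:=\frac1K\sum_{j\in B}\log g_j,\qquad\psi_B:=\frac1K\sum_{j\in B}\log Y_j,\qquad b_B:=\exp(\E\phi_B-\E\psi_B),
\]
where the expectations are over all variables, including $\cO$. By \eqref{eq:BL}, both $\phi_B$ and $\psi_B$ have variance at most $1/(\beta K)$. If $B\in\cG$, then
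\[
\Big|\log\frac{\bar d_B}{b_B}\Big|\le|\phi_B-\E\phi_B|+|\psi_B-\E\psi_B|+\frac1K\sum_{j\in B}\Big|\log\frac{g_j}{\bar d_BY_j}\Big| .
\]
Define $\delta_j:=\E\min\{1,|\log(g_j/(b_BY_j))|\}$ for $j\in B$, and $\delta_j:=1$ for indices of $J$ that lie in no block. Since $|\log x|\lesssim\sqrt{h(x)}+h(x)$, the last display gives
\begin{equation}\label{eq:delta}
\sum_{j\in J}\delta_j\lesssim\ell K^{-1/2}+\sqrt{\ell\,\E H_o}+\E H_o .
\end{equation}

We claim that $\E|g_j/\E g_j-Y_j|\lesssim\sqrt{\delta_j}$. This is trivial if $\delta_j>1/100$. Otherwise the log-concave variable $\xi:=g_j/b_B$ satisfies $\mathbb P[\xi\le300]\ge0.98$, so $\|\xi\|_2\lesssim1$ by Borell's lemma. We also have $\|Y_j\|_2\lesssim1$ and
\[
|\xi-Y_j|\le(\xi+Y_j)\min\{1,|\log(\xi/Y_j)|\}.
\]
By the Cauchy--Schwarz inequality, $\E|\xi-Y_j|\lesssim\sqrt{\delta_j}$. Finally, $\E|\xi/\E\xi-\xi|=|1-\E\xi|\le\E|\xi-Y_j|$, which proves the claim.

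Now choose the offset uniformly at random. By Proposition~\ref{prop:main}(ii), the right-hand side of \eqref{eq:delta} has average $O(\ell K^{-1/4}\log^2\ell)$. The claim and Jensen's inequality complete the proof.\qed

\subsection{Proof of Theorem \ref{thm:univ}}

For $K\ge m$, let $\nu^K$ be the law of $(X_1,\dots,X_m)$. With probability at least $1-m/K$, the indices $i,\dots,i+m-1$ lie in a single block of $Y$. In that case the corresponding entries of $Y$ have law $\nu^K$, by cyclic invariance. At most $m$ of the windows starting in $J$ leave $J$. So for $\ell^{1/16}\le K\le\ell^{1/8}$, Theorem~\ref{thm:rep} gives
\begin{equation}\label{eq:nuK}
\frac1\ell\sum_{i\in J}\BL(\operatorname{Law}(G_i),\nu^K)\lesssim mK^{-1/8}\log K .
\end{equation}

Let $K\le K'\le K^2$. Apply \eqref{eq:nuK} to both $K$ and $K'$, with $\ell=(K')^8$ and the same ensemble, for instance $V(\lambda)=|\lambda|^2$. The triangle inequality gives $\BL(\nu^K,\nu^{K'})\lesssim mK^{-1/8}\log K$. Summing along $K,K^2,K^4,\dots$ shows that $(\nu^K)$ is a Cauchy sequence. Its limit satisfies
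\[
\BL(\nu^K,\nu_{\beta,m})\lesssim mK^{-1/8}\log K .
\]

Now take $K=\lfloor\ell^{1/8}\rfloor$, so that $K^{-1/8}\log K\lesssim\ell^{-1/65}$. We may assume that $\ell$ is large and that $m\le K$, since both assertions are trivial otherwise. The first assertion follows from \eqref{eq:nuK}.

For the second, we replace $G_i$ by $(Y_i,\dots,Y_{i+m-1})$ and discard the windows that are not contained in one block. By Theorem~\ref{thm:rep}, this changes the average by $O(m\ell^{-1/65})$ in $L_1$. Given the offset, what remains is a sum of $O(\ell/K)$ independent terms, each bounded by $K/\ell$. Its standard deviation is $O(\sqrt{K/\ell})$, and its mean is $\int f\dd\nu^K+O(m/K)$.\qed

\subsection{Proof of Theorem \ref{thm:vol}}

For $s\in[0,\infty)^n$ with $\|s\|_E\le1$, let
\[
V(s):=-\beta\sum_{i<j}\log(s_i+s_j)-(\beta-1)\sum_i\log s_i,
\]
and let $V:=\infty$ elsewhere. The function $W(\lambda):=\min_tV(\lambda+t\one)$ is convex, lower semicontinuous and permutation invariant. Define $U$ and $Z$ by \eqref{eq:U}. Then $e^{-U(g)}$ is the maximum of $\mathcal J$ over the points of the domain of integration that have spacings $g$. In particular, $d_j=\sigma_{j+1}-\sigma_j$ and $e^{-U(d)}=\mathcal J(\sigma)$.

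We compute $\int\mathcal J$ in the coordinates $(s_1,g)$. Since $s_1\in[0,1]$, we have $\int\mathcal J\le Z$.

For the reverse bound, let $\theta:=n^{-2}$, and let $s(g)$ attain the maximum for given $g$. Because $\|\one\|_E\le n$, the points $(1-\theta)s(g)+t\one$ with $0\le t\le\theta/n$ belong to the domain. The function $\mathcal J$ is non-decreasing in the direction $\one$, and it is homogeneous of degree at most $\beta n^2$. Therefore
\[
\int\mathcal J\ge(1-\theta)^{\beta n^2+n}\,\frac\theta n\,Z .
\]
Thus $\log\int\mathcal J=\log Z+O(\log n)$. Proposition~\ref{prop:main}(i) with $K=\lfloor N^{1/8}\rfloor$ finishes the proof.\qed

\section{The conjecture for a single spacing --- a heuristic}

We close with our reason for believing Conjecture~\ref{conj}; it is not a proof. Convexity allows the force $F_k$ to jump at a single index, as it does for a Ky Fan norm. Such a jump would distort the $k$-th spacing if it were comparable to the local density $1/d_k$.

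However, \eqref{eq:force} is a discrete equation for the half-Laplacian, whose Green function is logarithmic. A jump of size $a$ at distance $r$ from both ends of the spectrum should therefore raise the local density by an amount of order $a\log r$. Measured against that density, every jump would then be $O(1/\log r)$ and would disappear in the limit. A proof would probably need a regularity theory like that of \cite{EY}, for potentials that are merely convex.

\end{document}
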